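\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}
\renewcommand{\Cap}{\operatorname{Cap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Monotonicity of normalized Riesz capacities]{Monotonicity of normalized Riesz capacities and the Clark--Laugesen conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\ge2$ and $q\in[n-2,n)$. For every real $p<q$, we show that the ratio of Riesz $q$-capacity to Riesz $p$-capacity of a compact set in $\R^n$ is largest for balls. This settles the Clark--Laugesen ball conjecture in the plane, and in all dimensions when $q\geq n-2$. It follows that balls minimize every Riesz capacity for given volume. For $q<n-2$, we prove the same inequality when $-2\le p<q$ and $n$ is large in terms of $q$. The extremal sets are determined in each case.
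\end{abstract}

\maketitle

\section{\bf Introduction}

In 1945, P\'olya and Szeg\H{o} \cite{PS} asked whether the disk has the largest Newtonian capacity among planar sets of given logarithmic capacity. Their question belongs to a two-parameter family of extremal problems.

Let $n\ge2$, let $K\subseteq\R^n$ be nonempty and compact, and let $\mathcal P(K)$ be the set of Borel probability measures on $K$. For $p<n$, put
\[
k_p(r)=\frac{r^{-p}-1}{p}\quad(p\ne0),\qquad k_0(r)=-\log r,\qquad
J_p(\mu)=\iint k_p(|x-y|)\dd\mu(x)\dd\mu(y).
\]
The \emph{Riesz $p$-capacity} of $K$ is defined by
\[
k_p\big(\Cap_p(K)\big)=\min_{\mu\in\mathcal P(K)}J_p(\mu),
\]
and a minimizer is called a \emph{$p$-equilibrium measure}. This is the usual capacity, normalized to scale like length. It is logarithmic for $p=0$ and Newtonian for $p=n-2>0$. A Borel set is \emph{$p$-negligible} if $p\ge0$ and all its compact subsets have zero $p$-capacity, or if $p<0$ and it is empty. Let $c_p$ be the $p$-capacity of the unit ball. Then
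\[
R_p(K)=\Cap_p(K)/c_p
\]
is the radius of the ball with the same $p$-capacity as $K$.

Clark and Laugesen \cite[Section~3]{CLratio} conjectured that balls maximize $\Cap_q/\Cap_p$, that is,
\begin{equation}\label{eq:conj}
R_q(K)\le R_p(K),\qquad p<q<n,
\end{equation}
provided that $p\ge0$ or $q\ge n-2$. Some restriction is needed. Indeed, $R_p(K)\to\frac12\diam K$ as $p\to-\infty$, and for fixed $q>0$ balls do not maximize $\Cap_q$ at given diameter in high dimensions \cite{BCH}.

Very recently, Su, Sun and Xiong \cite{SSX} proved \eqref{eq:conj} on the segment $p=n-2<q<n$, which contains the P\'olya--Szeg\H{o} problem. Deng \cite{Deng} gave a different proof. The pair $(p,q)=(0,n-2)$ is also settled in \cite{SSX} for $n\ge4$, by a rearrangement argument that covers $0<p<n-4$ as well. For $p\le-2$ and $q\ge n-2$, the inequality follows from \cite{SSX} and Szeg\H{o}'s isodiametric theorem; see \cite{CLratio,CLbm}. The limit $q\to n$ of \eqref{eq:conj} says that balls minimize $\Cap_p$ for given volume. Watanabe \cite{W} proved this for $n-2<p<n$; see also \cite{Bet,MH}, and Mattila \cite{Mat} for the question for general exponents.

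In this paper, we prove \eqref{eq:conj} on the whole region $q\ge n-2$.

\begin{theorem}\label{thm:main}
If $n\ge2$, $q\in[n-2,n)$, $p\in(-\infty,q)$ and $K$ is a nonempty compact set in $\R^n$, then
\[
\Cap_q(K)\le\frac{c_q}{c_p}\Cap_p(K).
\]
When $\Cap_p(K)>0$, equality holds if and only if there is a closed ball $B$ of positive radius such that $K\setminus B$ is $p$-negligible, with $B\subseteq K$ if $q>n-2$ and $\partial B\subseteq K$ if $q=n-2$.
\end{theorem}

Theorem~\ref{thm:main} contains both theorems of \cite{SSX}. It also gives the case left out there, namely $\Cap_1(K)\le\frac{\sqrt e}{2}\Cap_0(K)$ for $K\subseteq\R^3$. The case $q=n-2$ rests on a stronger statement about the distance between two points drawn independently from the equilibrium measure. Let $\nu$ be the uniform probability measure on the unit sphere.

\begin{theorem}\label{thm:order}
Let $n\ge2$ and let $\mu$ be the $(n-2)$-equilibrium measure of a compact set $K\subseteq\R^n$ with $\Cap_{n-2}(K)=1$. Then for every $\lambda>0$,
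\begin{equation}\label{eq:order}
\iint k_{n-2}\big(\max\{|x-y|,\lambda\}\big)\dd\mu\dd\mu
\le\iint k_{n-2}\big(\max\{|x-y|,\lambda\}\big)\dd\nu\dd\nu .
\end{equation}
Moreover, $J_p(\mu)\le J_p(\nu)$ for each $p<n-2$, with equality if and only if $\mu$ is a translate of $\nu$.
\end{theorem}

What is left of the conjecture is the triangle $0\le p<q<n-2$, which is empty when $n=2$. We settle each such pair $(p,q)$ in all but finitely many dimensions.

\begin{theorem}\label{thm:high}
For every $Q>0$ there is $N(Q)>Q+2$ with the following property. If $n\ge N(Q)$, $-2\le p<q\le Q$ and $K$ is a nonempty compact set in $\R^n$, then $R_q(K)\le R_p(K)$. When $\Cap_p(K)>0$, equality holds if and only if $\partial B\subseteq K$ and $K\setminus B$ is $p$-negligible for some closed ball $B$ of positive radius.
\end{theorem}

We do not prove \eqref{eq:conj} for $0\le p<q$ in the dimensions $q+2<n<N(q)$. The volume problem, however, is solved for all exponents and dimensions. Let $\omega_n$ be the volume of the unit ball.

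\begin{corollary}\label{cor:volume}
If $n\ge2$, $p<n$ and $K$ is a nonempty compact set in $\R^n$, then $|K|\le\omega_nR_p(K)^n$. When $|K|>0$, equality holds if and only if $K\setminus B$ is $p$-negligible for some closed ball $B\subseteq K$.
\end{corollary}

We outline the proofs. For Theorem~\ref{thm:order}, we sweep $\mu$ onto the level sets of its potential. The main point is a formula for the second derivative of an arbitrary interaction energy along the resulting curve of measures (Lemma~\ref{lem:second}). Only the Laplacian of the kernel appears in it, so superharmonic kernels give concave energies. The curve is formally a geodesic in Donaldson's space of volume forms \cite{Don}. Monotonicity formulas for single integrals over these level sets are due to Agostiniani and Mazzieri \cite{AM}.

For $n-2<p<q<n$, we extend the $q$-potential of $K$ to $\R^{n+1}$, as in \cite{CS}, and prove a sharp Lipschitz estimate in the hyperbolic metric (Lemma~\ref{lem:lip}). It turns the $q$-potential into a subsolution of the extension equation for every such $p$. The use of inversion, of nested balls and of a change of the dependent variable comes from \cite{SSX}, whose gradient inequality is the boundary limit of ours. The endpoint $q=n-2$ of our estimate was proved in \cite{Deng} by H\"older's inequality.

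For Theorem~\ref{thm:high}, we differentiate in the exponent. This leads to an attractive--repulsive energy, and we show that spheres minimize it in high dimensions. Results of this type were proved for other kernels by convexity \cite{DLM,FM}. Here we recover enough convexity by first confining the minimizers to a thin shell.

Section~\ref{sec:pre} contains background material. Theorems~\ref{thm:order}, \ref{thm:main} and \ref{thm:high} are proved in Sections~\ref{sec:order}, \ref{sec:main} and \ref{sec:high}.

\section{\bf Preliminaries}\label{sec:pre}

The origin is denoted by $o$, and $B_x(r)$ is the closed ball of radius $r$ about $x$. For $p>0$, put $U_p^\sigma(x)=\int|x-y|^{-p}\dd\sigma(y)$. The next lemma is standard; see \cite[Chapter~II]{L}, \cite[Chapter~4]{BHS} and \cite{CLmono}.

\begin{lemma}\label{lem:std}
Let $K\subseteq\R^n$ be nonempty and compact, and let $p<n$.
\begin{enumerate}
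\item $\Cap_p(K)$ is nonincreasing in $p$.
\item Suppose $\Cap_p(K)>0$. Each $p$-equilibrium measure $\mu$ satisfies $\int k_p(|x-y|)\dd\mu(y)\ge J_p(\mu)$ on $K$ outside a $p$-negligible set. If $p\ge0$, then $\mu$ is unique.
\item If $p\ge0$ and compact sets $K_j$ decrease to $K$, then $\Cap_p(K_j)\to\Cap_p(K)$. If this limit is positive, the equilibrium measures converge weakly to that of $K$.
\item If $p\in(n-2,n)$ and $\Cap_p(K)>0$, the \emph{$p$-capacitary measure} $\eta=\Cap_p(K)^p\mu$ satisfies $U_p^\eta\le1$ on $\R^n$ and $U_p^\eta=1$ Lebesgue-a.e. on $K$.
\end{enumerate}
\end{lemma}

For $p\in(n-2,n)$, define
\[
\beta_p(v)=\frac{\int_0^vu^{\frac p2-1}(1-u)^{\frac{n-p}2-1}\dd u}{\int_0^1u^{\frac p2-1}(1-u)^{\frac{n-p}2-1}\dd u}\quad(0\le v\le1),\qquad\beta_p(v)=1\quad(1\le v\le\infty).
\]
For the following facts, see \cite[Appendix~A]{CLmono} and \cite[Lemma~2.2]{SSX}.

\begin{lemma}\label{lem:ball}
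The function $p\mapsto c_p$ is continuous, $c_{n-2}=1$, and $c_p=2^{1+1/p}$ for $p\le-2$. If $-2\le p\le n-2$, then $\nu$ is a $p$-equilibrium measure of $B_o(1)$. If $n-2<p<n$, the $p$-capacitary measure of $B_o(\sqrt v)$ has a positive Lebesgue density in this ball, and its potential is $\beta_p(v/|x|^2)$. In particular, $\beta_p(v)\sim c_p^pv^{p/2}$ as $v\to0$.
\end{lemma}

\begin{lemma}\label{lem:eq}
Let $p<n$, let $B$ be a closed ball of positive radius, and let $K\supseteq\partial B$ be compact. If $p>n-2$, assume also that $B\subseteq K$. Then $\Cap_p(K)=\Cap_p(B)$ if and only if $K\setminus B$ is $p$-negligible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ball}, $K$ carries a $p$-equilibrium measure $\mu_B$ of $B$. We take it radial if $p\ge-2$, and supported on two antipodal points if $p<-2$. Hence $\Cap_p(K)\ge\Cap_p(B)$. If $K\setminus B$ is $p$-negligible, every measure of finite energy on $K$ is carried by $B$, so equality holds.

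Conversely, assume equality. If $p<-2$, a two-point test measure gives $2^{1/p}\diam K\le\Cap_p(K)=2^{1/p}\diam B$. As $\partial B\subseteq K$, this forces $K\subseteq B$. Let $p\ge-2$. The function $\int k_p(|x-y|)\dd\mu_B(y)$ equals $J_p(\mu_B)$ on $\partial B$. It is strictly smaller outside $B$, because every distance $|x-y|$ with $y\in B$ increases as $x$ moves radially away from $B$. Since $\mu_B$ is an equilibrium measure of $K$, Lemma~\ref{lem:std}(2) completes the proof.
\end{proof}

\section{\bf Proof of Theorem~\ref{thm:order}}\label{sec:order}

In this section, $k=k_{n-2}$ and $\omega=n\omega_n$. Thus $-\Delta k(|x|)=\omega\delta_o$ and
\begin{equation}\label{eq:scale}
k(\rho r)=\rho^{2-n}k(r)+k(\rho).
\end{equation}

Suppose for now that $K$ is a finite union of closed balls of positive radii, with $\Cap_{n-2}(K)=1$. Let $\Omega$ be the unbounded component of $\R^n\setminus K$. All its boundary points are regular. So $u(x)=\int k(|x-y|)\dd\mu(y)$ is continuous, vanishes outside $\Omega$, is negative and harmonic in $\Omega$, and tends to $s_\infty=k(\infty)\in[-\infty,0)$ at infinity. For $s\in(s_\infty,0]$, put
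\[
\mu_s=-\omega^{-1}\Delta\min\{u,s\},\qquad D_s=\{u>s\}.
\]
Then $\mu_s$ is a probability measure on $\{u=s\}$, it depends weakly continuously on $s$, and $\mu_0=\mu$. Since $u$ is real analytic in $\Omega$, its level sets in $\Omega$ have measure zero, and its critical values are locally finite in $(s_\infty,0)$ by \cite{Sou}. At a regular value, $d\mu_s=\omega^{-1}|\nabla u|\dd S$ on $\partial D_s$. Write
\[
v=\frac{\nabla u}{|\nabla u|^2},\qquad w(x,y)=v(x)-v(y).
\]

\begin{lemma}\label{lem:second}
Let $\Phi(z,s)$ be smooth on $\R^n\times\R$ and even in $z$, and let
\[
A(s)=\iint\Phi(x-y,s)\dd\mu_s(x)\dd\mu_s(y).
\]
Then $A$ is continuous on $(s_\infty,0]$ and $C^1$ on $(s_\infty,0)$. At every regular value $s<0$,
\begin{equation}\label{eq:second}
A''(s)=\iint\big(|w|^2\Delta_z\Phi+2w\cdot\nabla_z\Phi_s+\Phi_{ss}\big)\dd\mu_s\dd\mu_s .
\end{equation}
\end{lemma}

\begin{proof}
Let $s$ be regular and let $f$ be smooth. The outer normal of $D_s$ is $-\nabla u/|\nabla u|$, so
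\begin{equation}\label{eq:div}
\int_{D_s}\nabla f\dd x=-\omega\int fv\dd\mu_s .
\end{equation}
The definition of $\mu_s$, \eqref{eq:div} and the coarea formula give
\begin{equation}\label{eq:one}
\begin{aligned}
\frac{d}{ds}\int f\dd\mu_s&=-\frac1\omega\int_{D_s}\Delta f\dd x=\int v\cdot\nabla f\dd\mu_s,\\
\frac{d^2}{ds^2}\int f\dd\mu_s&=\frac1\omega\int_{\partial D_s}\frac{\Delta f}{|\nabla u|}\dd S=\int|v|^2\Delta f\dd\mu_s .
\end{aligned}
\end{equation}
The function $G(s_1,s_2,s_3)=\iint\Phi(x-y,s_3)\dd\mu_{s_1}(x)\dd\mu_{s_2}(y)$ is smooth near $(s,s,s)$. At that point, with double integrals taken against $\mu_s\otimes\mu_s$, \eqref{eq:one} yields
\[
G_{11}+G_{22}=\iint\big(|v(x)|^2+|v(y)|^2\big)\Delta_z\Phi,\quad
G_{13}+G_{23}=\iint w\cdot\nabla_z\Phi_s,\quad G_{33}=\iint\Phi_{ss}.
\]
For $G_{12}$, we use the volume integral in \eqref{eq:one} and then apply \eqref{eq:div} in each variable:
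\begin{align*}
G_{12}&=\frac1{\omega^2}\int_{D_s}\int_{D_s}\Delta_z^2\Phi(x-y,s)\dd x\dd y\\
&=-\frac1{\omega^2}\sum_{i=1}^n\int_{D_s}\int_{D_s}\partial_{x_i}\partial_{y_i}\big[\Delta_z\Phi(x-y,s)\big]\dd x\dd y
=-\iint v(x)\cdot v(y)\,\Delta_z\Phi .
\end{align*}
Summing all the $G_{ij}$ proves \eqref{eq:second}.

The continuity of $A$ follows from that of $\mu_s$. At regular values,
\[
A'(s)=\iint\Phi_s\dd\mu_s\dd\mu_s-\frac2\omega\int\int_{D_s}\Delta_z\Phi(x-y,s)\dd x\dd\mu_s(y).
\]
The right side is continuous on all of $(s_\infty,0)$, and the critical values are isolated. Hence $A$ is $C^1$ there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
\textbf{Step 1.} We prove \eqref{eq:order}. Approximate $K$ from outside by finite unions of balls, and rescale them to have capacity $1$. The kernel in \eqref{eq:order} is continuous, so by Lemma~\ref{lem:std}(3) it suffices to treat such unions.

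Write $s=k(\rho)$ with $\rho\ge1$. By \eqref{eq:scale}, $\ell(s):=k(\lambda\rho)=\lambda^{2-n}s+k(\lambda)$ is affine in $s$. Let $g$ be a smooth concave function on $\R$ that vanishes near $+\infty$, and take
\[
\Phi(z,s)=g\big(k(|z|)-\ell(s)\big)+\ell(s).
\]
This function is smooth, since it equals $\ell(s)$ near $z=o$. Away from $z=o$, $k(|z|)$ is harmonic, and the integrand of \eqref{eq:second} is
\[
g''\cdot\big(|w|^2|\nabla k|^2-2\ell'\,w\cdot\nabla k+(\ell')^2\big)\le g''\cdot(w\cdot\nabla k-\ell')^2\le0 .
\]
So $A$ is concave on $(s_\infty,0]$. Let $g$ tend uniformly to $\min\{\cdot,0\}$. We find that
\[
\iint k\big(\max\{|x-y|,\lambda\rho\}\big)\dd\mu_s\dd\mu_s=\rho^{2-n}T(\rho)+s
\]
is concave in $s$, where
\[
T(\rho)=\iint k\big(\max\{|x-y|/\rho,\lambda\}\big)\dd\mu_s\dd\mu_s .
\]

The image of $\mu_s$ under $x\mapsto x/\rho$ is $-\omega^{-1}\Delta\min\{u_\rho,0\}$, where
\[
u_\rho(x)=\rho^{n-2}\big(u(\rho x)-s\big)=\int k(|x-y/\rho|)\dd\mu(y).
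\]
These images have uniformly bounded supports, and $u_\rho\to k(|x|)$ in $L^1_{\rm loc}$ as $\rho\to\infty$. They therefore converge weakly to $-\omega^{-1}\Delta\min\{k(|x|),0\}=\nu$. Thus \eqref{eq:order} is the inequality $T(1)\le T(\infty)$.

If $n\ge3$, then $\rho^{2-n}T$ is a concave function of $\rho^{2-n}=1+(n-2)s$ that tends to $0$ at $0$. If $n=2$, then $T$ is a bounded concave function of $s\in(-\infty,0]$. In both cases $T$ is nonincreasing in $s$, hence nondecreasing in $\rho$. This proves \eqref{eq:order}.

\textbf{Step 2.} We compare the energies, for general $K$. If $p<n-2$ and $r>0$, then
\[
k_p(r)=(n-2-p)\int_0^\infty\big[k(\max\{r,\lambda\})-k(\max\{1,\lambda\})\big]\lambda^{n-3-p}\dd\lambda,
\]
because both sides vanish at $r=1$ and have derivative $-r^{-p-1}$. For fixed $r$ the integrand has one sign, and $J_p(\mu)$ and $J_p(\nu)$ are finite. By Fubini's theorem and \eqref{eq:order}, $J_p(\mu)\le J_p(\nu)$.

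\textbf{Step 3.} We characterize equality. Translates of $\nu$ clearly give equality. Suppose $J_p(\mu)=J_p(\nu)$. By continuity, \eqref{eq:order} is an equality for every $\lambda$. The right derivative in $\lambda$ of its left side is $k'(\lambda)\,(\mu\otimes\mu)\{|x-y|\le\lambda\}$. Hence $|x-y|$ has the same distribution under $\mu\otimes\mu$ as under $\nu\otimes\nu$. Translate $\mu$ to have barycenter $o$. Comparing the second and fourth moments of $|x-y|$ gives
\[
\int|x|^2\dd\mu=1,\qquad\int|x|^4\dd\mu+2\iint(x\cdot y)^2\dd\mu\dd\mu=1+\frac2n .
\]
The double integral is the trace of the square of the covariance matrix, so it is at least $1/n$. Hence $\int(|x|^2-1)^2\dd\mu\le0$, and $\mu$ is carried by the unit sphere. Since $J_{n-2}(\mu)=0=J_{n-2}(\nu)$, uniqueness of the equilibrium measure of $B_o(1)$ gives $\mu=\nu$.
\end{proof}

\section{\bf Proof of Theorem~\ref{thm:main}}\label{sec:main}

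In the next two lemmas, $q\in(n-2,n)$, $\Cap_q(K)>0$, and $\eta$ is the $q$-capacitary measure of $K$. Identify $\R^n$ with the hyperplane $t=0$ in $\R^{n+1}=\{z=(x,t)\}$, and put
\[
U(z)=\int|z-y|^{-q}\dd\eta(y).
\]
Then $0<U<1$ on $\R^{n+1}\setminus K$. Indeed, $U(x,t)<U(x,0)\le1$ for $t\ne0$, while $\Delta_xU>0$ on $\R^n\setminus K$ rules out a maximum there. For $r\in(n-2,n)$, let $b_r(\zeta)=\beta_r\big(\frac1{1+\zeta}\big)$, so that
\begin{equation}\label{eq:b}
b_r'<0,\qquad\frac{b_r''(\zeta)}{b_r'(\zeta)}=\frac{n-r-2}{2\zeta}-\frac n{2(1+\zeta)}\qquad(\zeta>0).
\end{equation}
Define $\zeta:\R^{n+1}\setminus K\to(0,\infty)$ by $U=b_q(\zeta)$. It is smooth and even in $t$.

\begin{lemma}\label{lem:lip}
For $t>0$ we have $|\nabla\log(\zeta/t)|\le1/t$, or equivalently,
\begin{equation}\label{eq:lip}
\frac{|\nabla\zeta|^2}{2\zeta}\le\frac{\zeta_t}{t}.
\end{equation}
If equality holds at a point where $\nabla_xU\ne0$, then $K$ contains a closed ball of radius $R_q(K)$.
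\end{lemma}

\begin{proof}
\textbf{Step 1.} We record two identities. Write $\beta=\beta_q$. For a bounded function $M$ on $(0,\infty)$ and $\tau>0$, put
\[
\cT M(\tau)=\frac n2(1+\tau)^{\frac q2}\tau^{\frac{n-q}2}\int_0^\infty M(v)(\tau+v)^{-\frac n2-1}\dd v .
\]
Let $M_0=\min\{\beta,\beta(v_0)\}$ with $0<v_0\le1$. Integration by parts and the substitution $u=(1+\tau)v/(\tau+v)$ give
\begin{equation}\label{eq:T0}
\cT M_0(\tau)=(1+\tau)^{\frac q2}\tau^{\frac{n-q}2}\int_0^{v_0}(\tau+v)^{-\frac n2}\beta'(v)\dd v=\beta\Big(\frac{(1+\tau)v_0}{\tau+v_0}\Big).
\end{equation}
In particular, $\cT\beta\equiv1$. Evaluating this at $\tau/r^2$ and rescaling $v$, we obtain
\begin{equation}\label{eq:T1}
\cT\big[\beta(\cdot/r^2)\big](\tau)=\Big(\frac{1+\tau}{r^2+\tau}\Big)^{\frac q2}.
\end{equation}
This holds for $r>0$, and by continuity for $r=0$.

\textbf{Step 2.} We represent $U$ along a hyperbolic geodesic. Fix a point $z_1$ with $t>0$ and a unit vector $e$ that is not vertical. There is a semicircle orthogonal to $\R^n$ that passes through $z_1$ in the direction $e$. The lemma is invariant under similarities of $\R^n$. So we may assume that the semicircle runs from a unit vector $\xi\in\R^n$ to $o$. It is then parametrized by
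\[
z(\tau)=\frac{(\xi,\sqrt\tau)}{1+\tau},\qquad\text{with height}\quad t(\tau)=\frac{\sqrt\tau}{1+\tau}\quad\text{and speed}\quad|z'(\tau)|=\frac{t(\tau)}{2\tau}.
\]
Let $z_1=z(\tau_1)$. Write $z^*=z/|z|^2$, and let $\lambda$ be the image of the finite measure $|y|^{-q}\dd\eta(y)$ under $y\mapsto y^*$. Since $|z^*-y^*|=|z-y|/(|z||y|)$, we have
\[
\int|z^*-y|^{-q}\dd\lambda(y)=|z|^qU(z).
\]
In particular, $U_q^\lambda(y)\le|y|^{-q}$ on $\R^n\setminus\{o\}$. Moreover, $z(\tau)^*=(\xi,\sqrt\tau)$, so \eqref{eq:T1} gives
\[
U(z(\tau))=\cT M(\tau),\qquad\text{where}\quad M(v)=\int\beta\Big(\frac v{|y-\xi|^2}\Big)\dd\lambda(y).
\]
The function $M$ is continuous and nondecreasing. If $\eta_v$ is the $q$-capacitary measure of $B_\xi(\sqrt v)$, then by Lemma~\ref{lem:ball},
\begin{equation}\label{eq:M}
M(v)=\int U_q^\lambda\dd\eta_v\le\int|y|^{-q}\dd\eta_v(y)=\beta(v).
\end{equation}

\textbf{Step 3.} We prove the estimate. By \eqref{eq:T0}, we can choose $v_0\in(0,1)$ with $\cT M_0(\tau_1)=U(z_1)$. The difference $D=M-M_0$ is nonpositive on $(0,v_0]$ by \eqref{eq:M}, is nondecreasing on $[v_0,\infty)$, and satisfies $\cT D(\tau_1)=0$. Hence there is $v_1\ge v_0$ with $D\le0$ on $(0,v_1]$ and $D\ge0$ on $[v_1,\infty)$. Using $\cT D(\tau_1)=0$ again, we find, with some $C>0$,
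\begin{equation}\label{eq:D}
(\cT D)'(\tau_1)=C\int_0^\infty D(v)\Big(\frac1{\tau_1+v_1}-\frac1{\tau_1+v}\Big)(\tau_1+v)^{-\frac n2-1}\dd v\ge0 .
\end{equation}
By \eqref{eq:T0}, $\cT M_0=b_q(\zeta_0)$, where $\zeta_0(\tau)=\frac{1-v_0}{v_0}\frac{\tau}{1+\tau}$. Since $b_q'<0$, it follows that at $\tau=\tau_1$,
\[
\frac d{d\tau}\log\frac{\zeta(z(\tau))}{t(\tau)}\le\frac d{d\tau}\log\frac{\zeta_0(\tau)}{t(\tau)}=\frac1{2\tau}=\frac{|z'(\tau)|}{t(\tau)} .
\]
Thus $\partial_e\log(\zeta/t)\le1/t$ at $z_1$. Nonvertical directions are dense, so the estimate follows.

\textbf{Step 4.} We treat equality. Suppose it holds at $z_1$, and $\nabla_xU(z_1)\ne0$. Then we may take $e$ in the direction of $\nabla\log(\zeta/t)$. Equality holds in \eqref{eq:D}, so $M=M_0$. From $M(v_0)=M(\infty)$, we see that $\lambda$ is carried by $B_\xi(\sqrt{v_0})$. From equality in \eqref{eq:M} at $v_0$, we see that $U_q^\lambda(y)=|y|^{-q}$ a.e. on this ball. As $v_0<1$, its image under inversion is a closed ball $B$. Thus $\eta$ is carried by $B$, and $U=1$ a.e. on $B$. If $\eta_B$ is the $q$-capacitary measure of $B$, then
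\[
\Cap_q(K)^q=\int U_q^{\eta_B}\dd\eta=\int U\dd\eta_B=\Cap_q(B)^q .
\]
So the $q$-equilibrium measure of $K$ is also that of $B$. Its support is $B$, and hence $B\subseteq K$.
\end{proof}

\begin{lemma}\label{lem:band}
If $n-2<p<q$, then $R_q(K)\le R_p(K)$. If equality holds, then $K$ contains a closed ball of radius $R_q(K)$.
\end{lemma}

\begin{proof}
For $r\in(n-2,n)$, consider the operator
\[
\cL_r=\Delta_z+\frac{r+1-n}{t}\,\partial_t
\]
on smooth functions that are even in $t$. At $t=0$ it equals $\Delta_x+(r+2-n)\partial_t^2$. Hence $\cL_rW\ge0$ at every local minimum of such a function $W$. For $y\in\R^n$ and $\delta\ge0$, direct differentiation gives
\begin{equation}\label{eq:kernel}
\cL_r\big(|z-y|^2+\delta^2\big)^{-\frac r2}=-r(r+2)\delta^2\big(|z-y|^2+\delta^2\big)^{-\frac r2-2}.
\end{equation}
In particular, $\cL_q\,b_q(\zeta)=0$ off $K$. Put $f=b_p(\zeta)\in(0,1)$. By \eqref{eq:b} and \eqref{eq:lip},
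\begin{equation}\label{eq:sub}
\cL_pf=-(q-p)\,b_p'(\zeta)\Big(\frac{\zeta_t}t-\frac{|\nabla\zeta|^2}{2\zeta}\Big)\ge0 .
\end{equation}
By evenness and continuity, this holds on all of $\R^{n+1}\setminus K$. As $|z|\to\infty$, we have $U\sim\Cap_q(K)^q|z|^{-q}$. So Lemma~\ref{lem:ball} gives $\zeta\sim|z|^2/R_q(K)^2$ and
\begin{equation}\label{eq:asym}
f(z)\sim c_p^pR_q(K)^p|z|^{-p}.
\end{equation}

\textbf{Step 1.} We prove the inequality. Let $0<\varepsilon<1$ and $K_\varepsilon=K+B_o(\varepsilon)\subseteq\R^n$. Let $\sigma_\varepsilon$ be the convolution of the $p$-capacitary measure of $K_\varepsilon$ with the uniform probability measure on $B_o(\varepsilon)$. Its mass is $\Cap_p(K_\varepsilon)^p$, and $U_p^{\sigma_\varepsilon}=1$ everywhere on $K$ by Lemma~\ref{lem:std}(4). By monotone convergence and compactness, there is $\delta>0$ such that the smooth function
\[
V(z)=\frac1{1-\varepsilon}\int\big(|z-y|^2+\delta^2\big)^{-\frac p2}\dd\sigma_\varepsilon(y)
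\]
exceeds $1$ on $K$. Then $V-f$ is positive near $K$ and tends to $0$ at infinity. Also $\cL_p(V-f)<0$ off $K$, by \eqref{eq:kernel} and \eqref{eq:sub}. So $V-f$ has no negative minimum, and
\[
f(z)\le V(z)\le\frac1{1-\varepsilon}\int|z-y|^{-p}\dd\sigma_\varepsilon(y),\qquad z\notin K .
\]
Along a sequence $\varepsilon\to0$, the measures $\sigma_\varepsilon$ converge weakly to a measure $\sigma$ on $K$ of mass $\Cap_p(K)^p$. Therefore
\[
W(z):=\int|z-y|^{-p}\dd\sigma(y)-f(z)\ge0,\qquad z\notin K .
\]
By \eqref{eq:asym}, $|z|^pW(z)\to c_p^p\big(R_p(K)^p-R_q(K)^p\big)$ at infinity. Hence $R_q(K)\le R_p(K)$.

\textbf{Step 2.} Suppose equality holds, so that $W=o(|z|^{-p})$. Put $a=p+1-n>-1$ and, for large $r$,
\[
m(r)=\int_{\mathbb S^n}W(r\theta)\,|\theta_{n+1}|^a\dd\theta .
\]
We have $\operatorname{div}(|t|^a\nabla W)=|t|^a\cL_pW\le0$ for $t\neq0$, and $|t|^aW_t\to0$ as $t\to0$. By the divergence theorem, $r^{p+1}m'(r)$ is nonincreasing. So $m$ is a nonnegative concave function of $r^{-p}$. Since $m=o(r^{-p})$, it vanishes identically. Thus $W=0$ near infinity, and \eqref{eq:sub} gives equality in \eqref{eq:lip} there. Finally, $\nabla_xU\ne0$ whenever $x$ lies outside the convex hull of $K$, so Lemma~\ref{lem:lip} applies.
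\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1.} We prove $R_q(K)\le R_p(K)$. We may assume $\Cap_q(K)>0$.

\textbf{Case 1.} Let $p\ge n-2$. For $p>n-2$, use Lemma~\ref{lem:band}. For $p=n-2$, that lemma and Lemma~\ref{lem:std}(1) give $R_q(K)\le R_r(K)\le\Cap_{n-2}(K)/c_r$ for $n-2<r<q$. Now let $r\to n-2$.

\textbf{Case 2.} Let $q=n-2$. Normalize $\Cap_{n-2}(K)=1$, and let $\mu$ be as in Theorem~\ref{thm:order}. If $p\ge-2$, then
\begin{equation}\label{eq:chain}
k_p(\Cap_p(K))\le J_p(\mu)\le J_p(\nu)=k_p(c_p),
\end{equation}
so $R_p(K)\ge1$. Theorem~\ref{thm:order} also gives $\iint|x-y|^m\dd\mu\dd\mu\ge\iint|x-y|^m\dd\nu\dd\nu$ for all $m>0$, whence $\diam K\ge2$. So for $p<-2$,
\begin{equation}\label{eq:diam}
\Cap_p(K)\ge2^{1/p}\diam K\ge c_p .
\end{equation}

\textbf{Case 3.} If $p<n-2<q$, then $R_q(K)\le R_{n-2}(K)\le R_p(K)$ by Cases 1 and 2.

\textbf{Step 2.} We characterize equality. A $p$-negligible set is $q$-negligible, so the stated condition is sufficient by Lemma~\ref{lem:eq}. Conversely, scale so that $R_p(K)=R_q(K)=1$. By Lemma~\ref{lem:eq}, it suffices to find in $K$ a unit ball if $q>n-2$, and a unit sphere if $q=n-2$.

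If $q>n-2$, choose $r$ between $\max\{p,n-2\}$ and $q$. Then $R_r(K)=1$ by Step~1, and Lemma~\ref{lem:band} provides the ball. If $q=n-2$ and $p\ge-2$, equality holds in \eqref{eq:chain}, so $\mu$ is a translate of $\nu$.

If $q=n-2$ and $p<-2$, then $\diam K=2$ by \eqref{eq:diam}. We use the Brunn--Minkowski inequality $\Cap_{n-2}(C+C')\ge\Cap_{n-2}(C)+\Cap_{n-2}(C')$ for convex bodies \cite{B83,B84}, in which equality forces homothety \cite{CJL,CC}. By Lemma~\ref{lem:std}(3), the inequality extends to compact convex sets. Let $C$ be the convex hull of $K$. Since $\frac12(C-C)\subseteq B_o(1)$,
\[
1\le\Cap_{n-2}(C)\le\Cap_{n-2}\big(\tfrac12(C-C)\big)\le1 .
\]
By uniqueness of equilibrium measures, a compact subset of a unit ball with $(n-2)$-capacity $1$ contains the boundary sphere. Hence $\frac12(C-C)=B_o(1)$, and $C$ has interior points. By the equality case, $C$ is a translate of $-C$, so it is a unit ball. The same uniqueness now gives $\partial C\subseteq K$.
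\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:volume}]
Choose $q$ between $\max\{p,n-2\}$ and $n$. Watanabe's inequality \cite{W} and Theorem~\ref{thm:main} give $|K|\le\omega_nR_q(K)^n\le\omega_nR_p(K)^n$. The condition for equality is necessary by Theorem~\ref{thm:main}. It is sufficient by Lemma~\ref{lem:eq}, since $p$-negligible sets have volume zero.
\end{proof}

\section{\bf Proof of Theorem~\ref{thm:high}}\label{sec:high}

In this section, $z=\frac12|x-y|^2$, $S=Q/2$, and $\nu_a$ is the uniform probability measure on $\partial B_o(a)$. For a compactly supported probability measure $\mu$, put
\[
I_\mu(s)=\iint z^{-s}\dd\mu\dd\mu,\qquad\Lambda_\mu(s)=-\frac1s\log I_\mu(s),\qquad\Lambda_\mu(0)=\iint\log z\dd\mu\dd\mu .
\]
Thus $J_{2s}(\mu)=k_{2s}\big(\sqrt2\,e^{\Lambda_\mu(s)/2}\big)$. For $s\in(-1,S]\setminus\{0\}$, define
\[
E(z)=\int_1^zu^{-s-1}\log u\dd u=\frac{1-z^{-s}(1+s\log z)}{s^2}\ge0,\qquad\cE(\mu)=\iint E(z)\dd\mu\dd\mu .
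\]
Suppose that $I=I_\mu$ is finite and positive near $s$, and let $\mu^b$ be the image of $\mu$ under $x\mapsto\sqrt b\,x$. Then $s^2\cE(\mu^b)=1-b^{-s}(I+sI\log b-sI')$. This is least when $\log b=I'/I$, and
\begin{equation}\label{eq:dil}
\min_{b>0}\cE(\mu^b)=\frac{1-\exp\big(s^2\Lambda_\mu'(s)\big)}{s^2}.
\end{equation}
Let $a=a(n,s)$ be the radius that minimizes $\cE(\nu_a)$, so that $2\log a=I_\nu'(s)/I_\nu(s)$.

\begin{lemma}\label{lem:sphere}
There is $N$, depending only on $S$, such that for $n\ge N$ and $s\in(-1,S]\setminus\{0\}$, every compactly supported probability measure $\mu$ on $\R^n$ satisfies $\cE(\mu)\ge\cE(\nu_a)$. Equality holds only for translates of $\nu_a$.
\end{lemma}

\begin{proof}
Below, $c$ and $C$ are positive constants depending only on $S$. The symbol $o(1)$ denotes a quantity bounded by a function of $n$ and $S$ that tends to $0$ as $n\to\infty$.

\textbf{Step 1.} We estimate the potential of the sphere. For $r>0$ and $0<m\le n-2$,
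\[
\int(x\cdot y)^2\dd\nu_r(y)=\frac{r^2|x|^2}n,\qquad\int|x-y|^{-m}\dd\nu_r(y)\le r^{-m}.
\]
The second bound holds because a radial superharmonic function is largest at $o$. So if $|x|$ and $r$ are $1+o(1)$, then $z\to1$ in $\nu_r$-probability, and each fixed negative power of $z$ is uniformly integrable. Uniformly in $s$, the functions $z^{-s}$, $z^{-s}\log z$, $E$, $E'$, $E''$ are equicontinuous at $1$ and bounded by $Cz^{-S-3}$ on $(0,8]$. It follows that $a=1+o(1)$ and $\cE(\nu_a)=o(1)$.

Write $F(|x|)=\int E(z)\dd\nu_a(y)$. For large $n$ this function is $C^2$ near $a$, and $2F'(a)=\frac d{dr}\cE(\nu_r)\big|_{r=a}=0$. Take $x=(\rho,0,\dots,0)$ with $\rho=1+o(1)$. Since $E'(1)=0$ and $E''(1)=1$,
\begin{equation}\label{eq:F}
F''(\rho)=\int\big(E''(z)(\rho-y_1)^2+E'(z)\big)\dd\nu_a(y)=1+o(1).
\end{equation}

\textbf{Step 2.} We confine the minimizers to a thin shell. By lower semicontinuity, $\cE$ has a minimizer $\mu$ in $\mathcal P(B_o(R))$ for each $R\ge a$. It suffices to show that every such $\mu$ is a translate of $\nu_a$. Varying the density of $\mu$ shows that $\int E(z)\dd\mu(y)=\cE(\mu)$ for $\mu$-a.e. $x$. By lower semicontinuity,
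\[
\int E(z)\dd\mu(y)\le\cE(\mu)\le\cE(\nu_a)=o(1)\qquad\text{for all }x\in\supp\mu .
\]
Now $E(z)\ge c\min\{1,(z-1)^2\}$. So $\mu(B_x(2))>\frac12$ for every $x\in\supp\mu$, and hence $\diam\supp\mu\le4$. Therefore $\int|z-1|\dd\mu(y)=o(1)$ on $\supp\mu$.

Translate $\mu$ to have barycenter $o$. Then $|x|^2+\int|y|^2\dd\mu=2+o(1)$ on $\supp\mu$, so $|x|=1+o(1)$ there. Since $x\cdot y=\frac12(|x|^2+|y|^2)-z$, we conclude that
\begin{equation}\label{eq:shell}
h(x):=\tfrac12(|x|^2-a^2)=o(1),\qquad\int|x\cdot y|\dd\mu(y)=o(1)\qquad(x\in\supp\mu).
\end{equation}
Put $\sigma=\mu-\nu_a$ and $H=\int h^2\dd\mu$. By \eqref{eq:F},
\begin{equation}\label{eq:expand}
0\ge\cE(\mu)-\cE(\nu_a)=2\int\big(F(|x|)-F(a)\big)\dd\mu+\cE(\sigma)=(1+o(1))H+\cE(\sigma).
\end{equation}

\textbf{Step 3.} We bound $\cE(\sigma)$ from below. Differentiate $z^{-s-1}=\Gamma(s+1)^{-1}\int_0^\infty\tau^se^{-\tau z}\dd\tau$ in $s$ and integrate in $z$. With $\psi=\Gamma'/\Gamma$, this gives
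\[
E(z)=\int_0^\infty(e^{-\tau z}-e^{-\tau})\,w(\tau)\dd\tau,\qquad w(\tau)=\frac{\tau^{s-1}\big(\log\tau-\psi(s+1)\big)}{\Gamma(s+1)} .
\]
The weight $w$ is negative before $\tau_0=e^{\psi(s+1)}\le S+1$ and positive after it. Also $\int_0^\infty\tau^2e^{-\tau}w\dd\tau=E''(1)=1$, and $|w|\le C\tau^{s-1}(1+|\log\tau|)$ because $1/\Gamma$ is entire. So there are $T>S+1$ and $\theta\in(0,1)$, depending only on $S$, such that for large $n$,
\begin{equation}\label{eq:w}
\int_0^T\tau^2e^{-a^2\tau}(w-\theta|w|)\dd\tau\ge\frac12,\qquad\int_0^T\tau^2|w|\dd\tau\le C .
\end{equation}
Since $w-\theta|w|$ has the sign of $\tau-\tau_0$, it follows that
\[
\gamma_j:=\frac1{j!}\int_0^T\tau^je^{-a^2\tau}(w-\theta|w|)\dd\tau\ge\frac{\tau_0^{j-2}}{2\,j!}>0\qquad(j\ge2).
\]

Expanding $e^{\tau x\cdot y}$ in a power series, we have
\[
G(\tau):=\iint e^{-\tau z}\dd\sigma\dd\sigma=e^{-a^2\tau}\sum_{j\ge0}\frac{\tau^j}{j!}\,|A_j+B_j(\tau)|^2\ge0,
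\]
where $A_j=\int x^{\otimes j}\dd\sigma$ and $B_j(\tau)=\int(e^{-\tau h}-1)\,x^{\otimes j}\dd\mu$. Note that $A_0=0$ and $A_1=0$. The measures $\mu$ and $\nu_a$ have finite energies and finite mutual energy, so Fubini's theorem gives
\[
\cE(\sigma)=\int_0^\infty Gw\dd\tau\ge\int_0^TGw\dd\tau .
\]
Let $\tau\le T$. For large $n$, \eqref{eq:shell} gives $|e^{-\tau h}-1|\le2\tau|h|$ and $|x\cdot y|\le2$ on $\supp\mu$. Using $2|h(x)h(y)|\le h(x)^2+h(y)^2$ and \eqref{eq:shell} again, we get for $j\ge1$
\[
|B_j|^2\le4\tau^2\iint|h(x)h(y)|\,|x\cdot y|^j\dd\mu\dd\mu\le o(1)\,2^j\tau^2H .
\]
For these $j$, we use the bound
\[
|A_j+B_j|^2w\ge|A_j|^2(w-\theta|w|)-2\theta^{-1}|B_j|^2|w| .
\]
For $j=0$, Taylor's formula gives $B_0^2=\tau^2\big(\int h\dd\mu\big)^2+o(1)\tau^2H$, and the first term contributes a nonnegative amount by \eqref{eq:w}. Summing over $j$, we obtain
\[
\cE(\sigma)\ge\sum_{j\ge2}\gamma_j|A_j|^2-o(1)H .
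\]
For large $n$, this and \eqref{eq:expand} force $A_j=0$ for all $j$. Thus all moments of $\sigma$ vanish, and $\mu=\nu_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Take $N(Q)>Q+2$ as in Lemma~\ref{lem:sphere}. We may assume $\Cap_q(K)>0$. Let $\mu$ be a $q$-equilibrium measure of $K$. The function $\Lambda=\Lambda_\mu-\Lambda_\nu$ is continuous on $[\frac p2,\frac q2]$ and differentiable in the interior. By \eqref{eq:dil} and Lemma~\ref{lem:sphere}, $\Lambda'(s)\le0$ at each interior point $s\ne0$. Since $-2\le p<q<n-2$, Lemma~\ref{lem:ball} gives
\[
R_q(K)=e^{\Lambda(q/2)/2}\le e^{\Lambda(p/2)/2}\le R_p(K).
\]

If $R_q(K)=R_p(K)$, then $\Lambda'(s)=0$ for some $s\ne0$. By \eqref{eq:dil} and Lemma~\ref{lem:sphere}, $\mu$ is the uniform measure on a sphere $\partial B\subseteq K$. Its radius is $R_q(K)=R_p(K)$, so $K\setminus B$ is $p$-negligible by Lemma~\ref{lem:eq}. The converse also follows from Lemma~\ref{lem:eq}.
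\end{proof}

\end{document}
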